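\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title{Zero energy states, planar boundaries and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a uniformly random lozenge tiling of a simply connected region, that is, a random perfect matching of a sharply terminated honeycomb. We call the boundary planar if the height along it stays within a bounded distance of a plane of non-extremal slope. We prove that the height fluctuations converge to the Gaussian free field for every convergent sequence of regions with planar boundary, however the edge is cut. This is the planar case of a conjecture of Kenyon and Okounkov. We also obtain an explicit asymptotic formula for the inverse Kasteleyn matrix. The proof starts from a count of the zeros of a zero energy state of the terminated honeycomb.
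\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lozenge tiling of a region of the triangular lattice is a perfect matching of a finite piece of the honeycomb lattice. It can also be viewed as a stepped surface in three dimensions. On a large region, a uniformly random surface is close to a deterministic limit shape \cite{CKP}. Kenyon and Okounkov \cite{KO} conjectured that its fluctuations are described by a Gaussian free field.

The main difficulty lies at the edge. All correlations are determinants built from the inverse of the Kasteleyn matrix $K$, which is the off-diagonal block of the tight binding Hamiltonian of the terminated honeycomb. This inverse is very sensitive to the way the lattice is cut. Even when the limit shape is a plane, the proofs known to us require a special cut.

Fix $p_1,p_2,p_3>0$ with $p_1+p_2+p_3=1$; these will be the densities of the three kinds of lozenge. We draw the triangular lattice in $\C$, with one vertex per unit area, as follows. Each black triangle has counterclockwise sides $v_1,v_2,v_3$, and the angle opposite to $v_j$ is $\pi p_j$. The remaining triangles are white. In this drawing the complex structure predicted in \cite{KO} is the standard one. An edge parallel to $v_j$ has \emph{type} $j$ and is oriented as $v_j$.

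A \emph{region} $R$ is a bounded simply connected open set whose boundary consists of lattice edges. Slits are allowed, and boundary points are understood as prime ends. Given a tiling of $R$, write $\one_e=1$ if the edge $e$ lies inside a lozenge, and $\one_e=0$ otherwise. The \emph{height}, measured from the plane of slope $p$, is defined on vertices by
\[
h(f+v_j)-h(f)=\one_{[f,f+v_j]}-p_j ,
\]
with $h=0$ at one boundary vertex. Its values on $\partial R$ do not depend on the tiling.

\begin{definition}
A tileable region is \emph{$M$-planar} if $\max_{\partial R}h-\min_{\partial R}h\le M$.
\end{definition}

\noindent\emph{In this article we prove the conjecture for all regions with planar boundary. Nothing is assumed about the regularity or the microscopic pattern of the edge.}

\begin{remark}[Rational edges]\label{rem:ffw}
Let $p_j=1/3$, and consider a straight rational edge in the sense of Fefferman, Fliss and Weinstein \cite{FFW}. In their notation, the signed number of bonds severed per period is
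\[
n_1+n_2+n_3+3(n^A_{\min}-n^B_{\min})=-s_2+3(n^A_{\min}-n^B_{\min}).
\]
Over one period, $h$ therefore changes by $0$, $\pm1/3$ or $\pm2/3$ for armchair-type, balanced zigzag-type and unbalanced zigzag-type edges respectively. Up to sign, this is the fraction of quasimomenta at which \cite{FFW} finds a zero energy edge state. So the planar rational edges are exactly those without a zero energy flat band. Our results cover, in particular, tileable polygons whose sides are arbitrary edges of armchair type.
\end{remark}

\subsection{Summary of results}

Let $D\ni0$ be a bounded simply connected domain. Let $\mathcal G_D$ be the Dirichlet Green function of $-\Delta$ in $D$, and set
\[
\mathcal E(\xi)=\frac1\pi\iint \mathcal G_D(z,z')\xi(z)\xi(z')\,d^2z\,d^2z',\qquad
\bar h(\xi)=\delta^2\sum_f\xi(\delta f)\big(h(f)-\E h(f)\big).
\]

\begin{enumerate}[leftmargin=*]
\item \emph{Height fluctuations (Section \ref{sec:height}).} The following is the main theorem.

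\begin{theorem}\label{thm:main}
Fix $p$ and $M$. Let $R_\delta$ be $M$-planar regions such that $\delta R_\delta\to D$ as $\delta\to0$, in the Carath\'eodory sense with respect to $0$. Let $h$ be the height of a uniformly random tiling of $R_\delta$. Then for every real $\xi\in C_c(D)$, the variable $\bar h(\xi)$ converges in law to a centered Gaussian of variance $\mathcal E(\xi)$, and $\Var\bar h(\xi)\to\mathcal E(\xi)$.
\end{theorem}

By linearity, the convergence holds jointly for finitely many test functions.

\item \emph{Counting zeros (Sections \ref{sec:count} and \ref{sec:arg}).} A real zero energy state defines a piecewise affine complex function $G$. For the state created by a source on the edge, $G$ has no zeros. If the boundary is planar, then $\arg G=\frac12\arg\varphi'+O(1)$ up to an additive constant, where $\varphi$ is the Riemann map of the region, and $|G|$ satisfies a Harnack inequality.

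\item \emph{Behavior at the edge (Section \ref{sec:walk}).} The same state defines a random walk. We show that a planar boundary absorbs this walk, with a uniform estimate of Beurling type.

\item \emph{Explicit formula (Section \ref{sec:formula}).} Theorem \ref{thm:K} gives the asymptotics of $K^{-1}$. The microscopic form of the edge enters only through a nowhere vanishing holomorphic factor, which cancels from the height correlations.
\end{enumerate}

\subsection{Relation to previous work and some open questions}

Kenyon proved convergence to the free field for domino tilings of Temperleyan domains \cite{K01}. Russkikh extended this to two further classes of boundaries \cite{Ru1,Ru2}. For lozenges, the closest results are those of Kenyon \cite{K08} and of Berestycki, Laslier and Ray \cite{BLR}. The first allows curved limit shapes without facets, and the second allows planar ones with very general contours. Both \emph{construct} approximating regions for which convergence holds. In Theorem \ref{thm:main} the regions are given in advance.

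Certain polygons with curved limit shapes have been treated by exact methods; see for instance \cite{Pe,BG}. Local statistics are known for general regions \cite{Ag}, and their stability under bounded changes of the boundary height was proved in \cite{La}. Chelkak, Laslier and Russkikh \cite{CLR} showed that convergence to the free field follows if $K^{-1}$ is suitably bounded in the bulk and the height correlations vanish at the boundary. Most of our work goes into proving statements of these two kinds. To our knowledge they were not available for arbitrary planar boundaries.

Our count of zeros resembles the method of \cite{FFW}. There, the zero energy equation splits into a three-term equation on each sublattice. The three terms form a triangle, whose angles count the roots of a trinomial in the unit disc, and this count is compared with the number of boundary conditions. A general region has no translation invariance, and hence no trinomial. We count the zeros of $G$ instead, again by adding up angles of triangles, and the boundary conditions force the total to vanish. The partial sums of the same count contain the boundary height, which takes over the role of the density of edge states (Remark \ref{rem:ffw}).

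Several tools are borrowed. The map $G$ goes back to Tutte's dissections into triangles \cite{Tu}, and is a t-holomorphic function in the language of \cite{CLR}. Primitives of products of two states appear in \cite{Ru1,CLR}. Our walk is the T-graph walk of Kenyon and Sheffield \cite{KS}, and states with sources on the boundary are used to build embeddings in \cite{KS,KLRR}. The moment computation in Section \ref{sec:diff} is Kenyon's \cite{K01,K08}. What we add are the estimates of Sections \ref{sec:arg}, \ref{sec:walk}, \ref{sec:formula} and \ref{sec:decor}, which are uniform over all $M$-planar regions.

We leave open the following questions. (a) Can the comparison argument of Section \ref{sec:arg} be adapted to curved limit shapes? (b) How fast may $M$ grow as $\delta\to0$? (c) Does the method extend to dominoes and to other periodic bipartite graphs?

\subsection{Structure of the paper}

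Section \ref{sec:frame} sets up the framework. In Section \ref{sec:count} we count the zeros of $G$, and in Section \ref{sec:arg} we control its argument and modulus. Section \ref{sec:walk} studies the random walk, with one technical proposition deferred to Appendix \ref{app}. Section \ref{sec:formula} treats $K^{-1}$, and Section \ref{sec:height} completes the proof of Theorem \ref{thm:main}.

\subsection{Notation}

\begin{enumerate}[leftmargin=*]
\item Lattice vertices are denoted by $f$. Black and white triangles are denoted by $b$ and $w$, and are identified with their centroids.
\item The \emph{depth} of a point is $d(z)=\operatorname{dist}(z,\partial R)$. A \emph{lattice hexagon} of radius $r$ is the convex hull of a ball of radius $r$ in the graph metric.
\item The constants $C,c,\alpha,A,r_0,r_1,\dots$ depend only on $p$ and $M$. Once $\delta$ appears, $C$ and $c$ may also depend on $D$ and on fixed compact subsets of $D$.
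\item $\varphi:R\to\DD$ is conformal, with $\varphi(0)=0$ and $\varphi'(0)>0$, and $\varphi_D$ is the same map for $D$. Carath\'eodory convergence gives $\varphi(\cdot/\delta)\to\varphi_D$ locally uniformly.
\item We use three classical estimates \cite{Law}. Koebe's theorem gives $|\nabla\arg\varphi'|\le C/d$. By Beurling's estimate, Brownian motion from $z$ travels a distance $\rho$ inside $R$ with probability at most $C(d(z)/\rho)^{1/2}$. Finally,
\begin{equation}\label{eq:diam}
\diam\varphi(V)\le C\big(\diam V/d(0)\big)^{1/2}\qquad\text{for connected }V\subset R .
\end{equation}
\end{enumerate}

\section{Mathematical framework}\label{sec:frame}

\subsection{The Kasteleyn matrix and its Bloch waves}

Put $K(w,b)=|v_j|$ if $w$ and $b$ share an edge of type $j$, and $K(w,b)=0$ otherwise. The triangles of $R$, joined across interior edges, form a subgraph $\Gamma$ of the honeycomb. We write $K^{-1}$ for the inverse of the restriction of $K$ to $\Gamma$; it exists by Kasteleyn's theorem. All tilings of $R$ contain the same number of lozenges of each kind, so the weights do not alter the uniform measure. By \cite{K97}, the edge $e$ between $w$ and $b$ satisfies $\E\one_e=K(w,b)K^{-1}(b,w)$, and for distinct edges
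\begin{equation}\label{eq:det}
\E\prod_{i=1}^n(\one_{e_i}-\E\one_{e_i})=\det\big[\one_{i\ne j}\,K(w_i,b_i)K^{-1}(b_i,w_j)\big].
\end{equation}

Let $u_j=v_j/|v_j|$. The six edges around a vertex have types $1,2,3,1,2,3$ in one of the two cyclic directions. Hence there are complex numbers $\eta_w,\eta_b$ of modulus one such that $\eta_w\eta_b=u_j$ across every edge of type $j$. Since $v_1+v_2+v_3=0$,
\[
\sum_wK(w,b)\eta_w=0,\qquad \sum_bK(w,b)\eta_b=0 .
\]
These are the Bloch waves at a Dirac point. On the whole lattice, $K$ has a real two-sided inverse \cite{KOS,K08}, which in our coordinates satisfies
\begin{equation}\label{eq:full}
K_\infty^{-1}(b,w)=\Re\frac{i\eta_b\eta_w}{\pi(b-w)}+O(|b-w|^{-2}).
\end{equation}

\subsection{Removal of forced edges}

A bipartite graph is \emph{elementary} if it is connected and each of its edges lies in a perfect matching.

\begin{lemma}\label{lem:cut}
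Cut an $M$-planar region $R$ along every edge $e$ for which $\one_e=0$ in all tilings. The cuts have bounded depth, and each piece is an $M$-planar region with an elementary graph.
\end{lemma}

\begin{proof}
We use two facts from \cite{Th}. Any two tilings are connected by flips, each of which changes $h$ at one vertex. The smallest and largest heights at $f$ are
\[
\max_{f'\in\partial R}\big(h(f')-\ell(f',f)\big)\qquad\text{and}\qquad \min_{f'\in\partial R}\big(h(f')+\ell(f,f')\big),
\]
where $\ell$ is the directed distance in which an edge of type $j$ has length $p_j$.

An endpoint $f$ of a cut edge is never flipped, so $h(f)$ is deterministic. By the two formulas, $f$ lies on a directed path from $\partial R$ to $\partial R$ along which $\one_e=0$ in every tiling. The height decreases by at least $\min p_j$ at each step of this path. So the path has bounded length, and $h(f)$ lies between two boundary heights. All cuts are thus connected to $\partial R$, so the pieces are simply connected and $M$-planar. Their graphs are elementary by construction.
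\end{proof}

In Theorem \ref{thm:main} we may replace $R_\delta$ by the piece containing $0$. This changes neither the Carath\'eodory limit nor, for small $\delta$, the law of $\bar h(\xi)$.

\smallskip
\noindent\textbf{Convention:} \emph{From now on $R$ is $M$-planar, and $\Gamma$ is elementary with more than two vertices.}
\smallskip

Such a graph is $2$-connected, and $\Gamma\setminus\{b,w\}$ has a perfect matching for every $b$ and $w$ \cite[Section 4.1]{LP}.

\subsection{Zero energy states}

A \emph{white state} on a set is a real function $\chi$ with $\sum_wK(w,b)\chi(w)=0$ at every $b$ in that set. A \emph{black state} is a real function $\psi$ with $\sum_bK(w,b)\psi(b)=0$ at every $w$ in the set.

\begin{lemma}\label{lem:approx}
Fix $0<t<1$. The following statements hold for either color, with constants depending on $t$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Let $\chi$ be a state on $B(z,r)$ with $|\chi|\le1$ on $B(z,r)\setminus B(z,tr)$. Then $\chi(w)=\Re(\eta_wg(w))+O(1/r)$ on $B(z,tr)$, where $g$ is holomorphic and $|g|\le C$.
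\item Let $g$ be holomorphic on $B(z,r)$ with $|g|\le1$. Then some state on $B(z,tr)$ equals $\Re(\eta_wg(w))+O(1/r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Multiply $\chi$ by a smooth cutoff which varies only in the middle third of the annulus. Applying $K$ gives $O(r^2)$ nonzero values, each of size $O(1/r)$. Now apply $K_\infty^{-1}$ and use \eqref{eq:full}.

(b) Let $w_j$ be the neighbor of $b$ across its side $v_j$. Then $\sum_jv_j=0$ and $\sum_jv_jw_j=2\oint_{\partial b}z\,dz=0$. So $\Re(\eta g)$ solves the equation up to an error $O(r^{-2})$. Removing this error by means of $K_\infty^{-1}$ changes the function by $O(1/r)$.
\end{proof}

For a white state $\chi$, there is a unique $G(b)\in\C$ such that
\[
\chi(w)=\Re\big(\eta_wG(b)\big)\qquad\text{for the three neighbors $w$ of $b$.}
\]
The black centroids form a triangular lattice with two kinds of cells. A \emph{vertex cell} surrounds a vertex $f$, and a \emph{white cell} surrounds a centroid $w$. Every side separates cells of different kinds. We extend $G$ affinely to each cell.

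\begin{lemma}\label{lem:tutte}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $G$ maps the cell of $w$ into the line $\Re(\eta_w\zeta)=\chi(w)$.
\item $G$ is complex affine on the cell of $f$. If the three values of $\chi$ around $f$ are all $\ge0$ or all $\le0$, then $G$ vanishes somewhere on this closed cell.
\item If $U$ is bounded and open, $G$ is defined on $\overline U$, and $\zeta\in G(U)\setminus G(\partial U)$, then $\deg(G,U,\zeta)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition. For (b), let $w_j$ be the white triangle at $f$ whose side opposite to $f$ has type $j$. Then $\eta_{w_j}u_j=\kappa$ is independent of $j$. The two black neighbors of $w_j$ at $f$ differ by $\pm v_j$, and by (a) their images differ by a real multiple of $i\bar\kappa v_j$. The three multiples agree because the image triangle closes up. So $G$ is complex affine. The functions $|v_j|\big(\chi(w_j)-\Re(\eta_{w_j}\zeta)\big)$ vanish on the sides of the image and have a constant sum. If this sum is nonzero, they are proportional to the barycentric coordinates of $\zeta$, and we take $\zeta=0$. If the sum is zero, the sign hypothesis forces $G=0$ on the cell.

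For (c), let $Z=U\cap G^{-1}(\zeta)$, a compact set. By (a), $Z$ meets a vertex cell. If $G$ were constant on every vertex cell meeting $Z$, then $Z$ would spread from cell to cell until it reached $\partial U$. So $Z$ meets a cell on which the Jacobian is positive. Hence there are regular values arbitrarily close to $\zeta$ with a preimage in $U$. The Jacobian is nowhere negative, so the degree is at least one.
\end{proof}

\subsection{Potentials}

Given a white state $\chi$ and a black state $\psi$, assign to the oriented edge between $w$ and $b$ the increment
\begin{equation}\label{eq:pot}
dW=K(w,b)\chi(w)\psi(b).
\end{equation}
These increments sum to zero around each triangle. We call their primitive $W$ the \emph{potential} of $\psi$; the state $\chi$ will be fixed in the next section.

The form $dO=K(w,b)\eta_w\bar\eta_b$ is also closed. Lattice translations multiply it by constants of modulus one, which are not all equal to $1$. They therefore act on the values of $O$ by commuting isometries with a common fixed point, and so $O$ is bounded. Suppose now that $r\to\infty$ and
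\[
\chi(w)=\Re\big(\eta_wg(w/r)\big)+o(1),\qquad \psi(b)=\Re\big(\eta_bF(b/r)\big)+o(1),
\]
with $g$ and $F$ holomorphic. Then $dW=\frac12\Re(gFv_j)+\frac12\Re(g\bar F\,dO)+o(1)$. Summation by parts removes the second term, so up to an additive constant
\begin{equation}\label{eq:potlim}
r^{-1}W(rz)\longrightarrow\tfrac12\Re\int^z gF\,dz .
\end{equation}

\section{Counting the zeros of a zero energy state}\label{sec:count}

Choose a black triangle $b_0$ with a side on $\partial R$. For the rest of the paper,
\[
\chi(w)=K^{-1}(b_0,w).
\]
Across each black boundary side we give $\chi$ the value $0$, except at $b_0$, where we give it the value $-1/|v_j|$ if that side has type $j$. Then $\chi$ satisfies the equation at every black triangle of $R$.

Let $b_0,w_1,b_1,\dots,w_m,b_m=b_0$ be the outer cycle of $\Gamma$, traversed counterclockwise. The map $G$ is defined on the complex $\Sigma$ formed by the cells of the interior vertices and of the white triangles with three neighbors in $\Gamma$. This complex is a topological disc bounded by the polygon $b_0b_1\cdots b_m$.

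\begin{lemma}\label{lem:sign}
We have $(-1)^{i-1}\chi(w_i)>0$ for $1\le i\le m$, and $m$ is odd.
\end{lemma}

\begin{proof}
Add to $\Gamma$ an exterior edge $b_0w_i$ of weight $(-1)^{i-1}$, creating a face of length $2i$. Kasteleyn's sign condition still holds. So $\det K$ is multiplied by $1+Z'/Z$, where $Z$ and $Z'>0$ are the weighted numbers of matchings of $\Gamma$ and $\Gamma\setminus\{b_0,w_i\}$. By linear algebra this factor equals $1+(-1)^{i-1}\chi(w_i)$. The same argument applied clockwise gives $\chi(w_m)>0$.
\end{proof}

We measure the direction of the outer cycle by the normals to the sides which it crosses. In a triangle whose third side has type $l$, the cycle turns by $+\pi p_l$ if that side is on $\partial R$, and by $-\pi p_l$ otherwise. Let $\tau^\bullet$ and $\tau^\circ$ be the sums of the turning angles at the black and at the white triangles of an arc of the cycle.

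\begin{lemma}\label{lem:turn}
We have $\tau^\bullet-\tau^\circ=-2\pi\Delta h+O(1)$, where $\Delta h$ is the change of height along the corresponding arc of $\partial R$. For the whole cycle, $\tau^\bullet=\tau^\circ=\pi$.
\end{lemma}

\begin{proof}
Write the turning angle as $2\pi p_l\one\{\text{third side on }\partial R\}-\pi p_l$. A boundary side of type $l$ changes $h$ by $-p_l$ if its triangle is black, and by $+p_l$ if it is white. So the first terms contribute $-2\pi\Delta h$. Next, $p_l=1-p_j-p_k$, where $j$ and $k$ are the types of the two sides crossed. So the alternating sum of the second terms telescopes. On the whole cycle both contributions vanish, and $\tau^\bullet+\tau^\circ=2\pi$.
\end{proof}

\begin{proposition}\label{prop:count}
The map $G$ has no zero on $\Sigma$. In particular, $\chi$ takes a positive and a negative value around every interior vertex. A continuous branch $\theta$ of $\arg G$ changes by $-\tau^\bullet+O(1)$ along any arc of the outer cycle.
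\end{proposition}

\begin{proof}
Put $\nu_i=(-1)^{i-1}\bar\eta_{w_i}$. By Lemmas \ref{lem:tutte}(a) and \ref{lem:sign}, the segment $[G(b_{i-1}),G(b_i)]$ lies in the open half-plane $\Re(\bar\nu_i\zeta)>0$. Suppose the cycle enters $b_i$ through a side of type $j$ and leaves through a side of type $k$. Its direction is then multiplied by $-u_k/u_j$, while $\nu_{i+1}/\nu_i=-u_j/u_k$ for $0<i<m$. So at $b_i$ the half-plane rotates by minus the turning angle. As $G(b_i)$ lies in both half-planes, $\arg G$ follows these rotations to within $\pi/2$.

At $b_0$ the sign does not alternate. If $\tau_0\in(0,\pi)$ is the turning angle there, the half-plane rotates by $\pi-\tau_0$. The total rotation is therefore $\pi-\tau^\bullet=0$. Hence $G(\partial\Sigma)$ has winding number zero about the origin. Now apply parts (c) and (b) of Lemma \ref{lem:tutte}.
\end{proof}

\section{The argument and the modulus of $G$}\label{sec:arg}

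\begin{proposition}\label{prop:arg}
The oscillation of $\theta-\frac12\arg\varphi'$ over the black triangles of $R$ is at most $C$.
\end{proposition}

\begin{proof}
Put $a=\frac12\arg\varphi'$. Along $\partial R$, the sum of $\arg\varphi'$ and the tangent angle varies by $2\pi$. By Lemma \ref{lem:turn} and planarity, the tangent angle changes along an arc by $\tau^\bullet+\tau^\circ+O(1)=2\tau^\bullet+O(1)$. Across an edge of $\Sigma$, both $\theta$ and $a$ change by $O(1)$. By Schwarz reflection and Koebe's theorem, $a$ also changes by $O(1)$ between the midpoint of a boundary side and the centroid of its triangle. So Proposition \ref{prop:count} bounds the oscillation of $\theta-a$ over the triangles of any given bounded depth.

To pass to larger depths we use a barrier. Choose a smooth $k\ge0$ which vanishes where $d\le1$, is at least $d^{-9/4}$ where $d\ge2$, and satisfies $|\nabla^nk|\le Cd^{-9/4-n}$ for $n\le2$. Let $S$ be its Green potential, so that $\Delta S=-k$. Brownian motion started in $\{d<2^n\}$ leaves $R$ within time $4^n$ with probability at least $c$. Its expected total time in that set is therefore $O(4^n)$. Hence $0\le S\le C$, and interior estimates give $|\nabla^nS|\le Cd^{-n}$ for $n\le3$.

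Fix a large constant $r_0$. Suppose that the maximum of $\theta-a-S$ over $\{d\ge r_0\}$ is attained at a point $z_0$ of depth $r\ge2r_0$. Taylor's formula gives
\[
S(z)=q(z)-\tfrac14k(z_0)|z-z_0|^2+O\big(|z-z_0|^3r^{-3}\big),
\]
where $q$ is a harmonic quadratic polynomial. Let $U=a+q+\text{const}$, with $U(z_0)=\theta(z_0)$, and let $\mu=r^{-11/12}/10$. Then
\begin{equation}\label{eq:circle}
\theta-U\le-2\mu\qquad\text{on the circle }|z-z_0|=r^{2/3}.
\end{equation}

Let $g$ be holomorphic with $\arg g=U$ and $g(z_0)=G(z_0)$. As $U$ has bounded oscillation on $B(z_0,r/2)$, we have $|g|\asymp|G(z_0)|$ on $B(z_0,r/4)$. By Lemma \ref{lem:approx}(b), there is a white state whose map satisfies $\tilde G=g\,(1+O(1/r))$ on $B(z_0,r/8)$. Adding a real Bloch wave adds a constant to $\tilde G$, so we may assume that $\tilde G(z_0)=G(z_0)$.

Let $V$ be the component of $\{\theta-U>-\mu\}$ containing $z_0$. It lies inside the circle in \eqref{eq:circle}. On $\partial V$ we have $\arg(G/\tilde G)=-\mu+O(1/r)$, so $(G-\tilde G)/\tilde G$ lies in the open lower half-plane. Therefore
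\[
\deg(G-\tilde G,V,0)=\deg(\tilde G,V,0)=0 .
\]
But $G-\tilde G$ is the map of a white state, and it vanishes at $z_0$. This contradicts Lemma \ref{lem:tutte}(c). So the maximum is attained at bounded depth. The minimum of $\theta-a+S$ is treated in the same way.
\end{proof}

By Koebe's theorem, it follows that $\theta$ has bounded oscillation on $B(z,d(z)/2)$ when $d(z)$ is large. It also follows that, in any lattice hexagon whose interior lies in $R$,
\begin{equation}\label{eq:log}
|\theta(b)-\theta(b')|\le C\log(2+|b-b'|).
\end{equation}

\begin{proposition}\label{prop:mod}
After increasing $r_0$, we have $|G(z')|\asymp|G(z)|$ whenever $d(z)\ge r_0$ and $|z'-z|\le d(z)/2$.
\end{proposition}

\begin{proof}
By chaining, it suffices to treat $|z'-z|\le\eps d(z)$ for some fixed $\eps>0$, with $z$ a black centroid. Normalize $|G(z)|=1$. Let $\Lambda_k$, for $k\le n\asymp d(z)$, be the concentric hexagons of cells around $z$ which lie in $B(z,d(z)/2)$. Let $\mathcal A(k)$ be the spherical area of $G(\Lambda_k)$, counted with multiplicity, and let $\mathcal L(k)$ be the spherical length of $G(\partial\Lambda_k)$.

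The spherical area form is a multiple of $dt\wedge d\theta$, where $t=|G|^2/(1+|G|^2)$. Since $\theta$ has bounded oscillation, Stokes' theorem gives $\mathcal A(k)\le C\mathcal L(k)$.

Every edge of $\partial\Lambda_k$ is a side of a vertex cell, whose image is a triangle of fixed shape. Consider such a triangle, of diameter $s$ and at distance $y$ from $0$. Its spherical perimeter is at most $C\lambda$ and its spherical area is at least $c\lambda^2$, where $\lambda=\min(s,1+y)/(1+y)^2$. By Cauchy--Schwarz,
\begin{equation}\label{eq:LA}
\sum_{1\le k<l}\mathcal L(k)^2/k\le C\mathcal A(l).
\end{equation}
For $k<l\le n$ we get $\mathcal A(k)^2(l-k)/n\le C\mathcal A(l)$, and hence
\[
\mathcal A(k)\le\tfrac12\mathcal A(l)+Cn/(l-k).
\]
Iterate this from $k=\lfloor n/2\rfloor$ with increments $\lfloor(3/4)^jn/10\rfloor$, as long as these are positive. The number $J$ of steps satisfies $2^{-J}\le Cn^{-2}$, and trivially $\mathcal A(n)\le Cn^2$. Thus $\mathcal A(\lfloor n/2\rfloor)\le C$.

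By \eqref{eq:LA}, some $k\in[\eps n,n/2]$ has $\mathcal L(k)^2\le C/\log(1/\eps)$. For small $\eps$, the curve $G(\partial\Lambda_k)$ then lies in a small closed spherical disc. The complement of this disc is connected and contains $0$ or $\infty$, where the degree of $G$ vanishes. By Lemma \ref{lem:tutte}(c), all of $G(\Lambda_k)$ lies in the disc. The disc thus contains $G(z)$, and so $|G|\asymp1$ on $\Lambda_k$.
\end{proof}

Together with Lemma \ref{lem:approx}(a), this gives a compactness property which we use repeatedly. On a disc of radius $r\to\infty$ lying at depth at least $cr$, the normalized and rescaled map $G$ converges along a subsequence to a holomorphic function without zeros.

\section{A random walk and its behavior at the edge}\label{sec:walk}

\subsection{Definition of the walk}

On a black triangle $b$, the three numbers $x=K(w,b)\chi(w)$ sum to zero, and they do not all vanish. The increments of a potential around $b$ are $x\psi(b)$. If no $x$ vanishes, two sides carry the same sign, and we call their common vertex the \emph{middle} of $b$. By Lemma \ref{lem:sign} and our choice of the exterior value at $b_0$, a middle is never on $\partial R$.

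Call $w$ \emph{null} if $\chi(w)=0$. By Lemma \ref{lem:sign} and Proposition \ref{prop:count}, the vertices of a null triangle are interior, are not middles, and belong to no other null triangle. Potentials are constant on a null triangle, and we treat its three vertices as a single site. Every other interior vertex is the middle of exactly one black triangle.

The walk is absorbed on $\partial R$, and otherwise moves as follows.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item From the middle of $b$, it moves along one of the two adjacent sides of $b$, with probabilities proportional to $1/|x|$.
\item From a null triangle $w$, it moves to the far vertex of a neighbor $b$, with probability proportional to $K(w,b)/|x_b|$. Here $x_b$ is the value of $x$ on the side of $b$ which follows the common side counterclockwise.
\end{enumerate}

Potentials are harmonic for this walk. In case (i) this is immediate. In case (ii), Proposition \ref{prop:count}, applied at the vertices of $w$, shows that the three numbers $x_b$ have the same sign. The mean value property is then the equation $\sum_bK(w,b)\psi(b)=0$.

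Conversely, let $H$ be harmonic at the interior vertices in a closed lattice hexagon $Q$ whose interior lies in $R$, and suppose that $H$ takes a single value on $\partial R$. Then on each black triangle of $Q$ the increments of $H$ are proportional to the numbers $x$, which defines $\psi(b)$. The equation for $\psi$ holds at each $w$ whose three neighbors lie in $Q$. It follows from (ii) if $w$ is null, and from the closedness of $dH$ otherwise. So $H$ is a potential on $Q$.

Finally, the walk is absorbed almost surely. Indeed, the complex potential of $\psi=\eta$ is a bounded martingale which changes at every step.

\subsection{Interior estimates}

\begin{lemma}\label{lem:grad}
If $r_0\le r\le d(z)/2$ and $W$ is the potential of a black state $\psi$ on $B(z,r)$, then
\[
|G(z)|\,|\psi(b)|\le Cr^{-1}\osc_{B(z,r)}W\qquad\text{for }b\in B(z,r/2).
\]
\end{lemma}

\begin{proof}
Normalize $|G(z)|=1$ and $\osc W=1$. By \eqref{eq:pot} and Proposition \ref{prop:mod}, we have $|\psi|\le C$ on the triangles contained in the disc. Let $b$ maximize $s|\psi(b)|$ among them, where $s=r-|b-z|$. Suppose that this maximum tends to infinity along a sequence. Then $s\to\infty$, and $|\psi|\le2|\psi(b)|$ on $B(b,s/2)$. Rescale by $s$. By Lemma \ref{lem:approx}(a), the state $\psi/|\psi(b)|$ has a holomorphic subsequential limit $F$ with $F(0)\ne0$, and $G$ has a limit $g$ without zeros. The oscillation of $W/(s|\psi(b)|)$ tends to zero, so \eqref{eq:potlim} gives $gF=0$. This is a contradiction.
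\end{proof}

\begin{lemma}\label{lem:exit}
Suppose $r\to\infty$ and $d(f)\ge4r$. Then the rescaled exit point from $B(f,r)$ of the walk started at $f$ converges in law to the uniform measure on the unit circle, uniformly in $R$, $b_0$ and $f$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $G/|G(f)|$ has a limit $g$ on the rescaled disc of radius $3/2$. Let $P$ be a polynomial, and apply Lemma \ref{lem:approx}(b) to $F=2P'/g$. By \eqref{eq:potlim}, we obtain harmonic functions for the walk which converge to $\Re P$. By optional stopping, every limiting exit law integrates $\Re P$ to $\Re P(0)$.
\end{proof}

We may therefore compare the walk with Brownian motion through any fixed number of discs. In particular, consider a curve of length at most $Cr$ and depth at least $cr$. For large $r$, the walk follows it to within $\eps r$ with probability at least $c(\eps)>0$.

\subsection{Absorption at the edge}

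The next proposition is a Harnack inequality which holds up to and including the edge. Its proof is in Appendix \ref{app}.

\begin{proposition}\label{prop:hex}
For every sufficiently large integer $r$ there is a constant $C(r)$ with the following property. Let $Q$ be a lattice hexagon of radius $r$ and center $f$ whose interior lies in $R$. If $W\ge0$ is a potential on $Q$, then $\max_QW\le C(r)W(f)$.
\end{proposition}

Call a vertex $f$ \emph{good} if, with probability at least $c$, the walk from $f$ is absorbed before it travels the distance $A(d(f)+r_1)$.

\begin{proposition}\label{prop:kill}
The constants $c,A,r_1$ can be chosen so that every vertex of depth at least $r_1/2$ is good. Moreover, every vertex $f$ of depth in $[r_1/2,2r_1]$ is joined to $\partial R$ by a path of good vertices in $B(f,Ar_1)$.
\end{proposition}

We call such a path a \emph{gate}.

\begin{proof}
By Beurling's estimate, we can choose $A_0$ so that Brownian motion from $z$ travels the distance $A_0d(z)/2$ inside $R$ with probability less than $1/10$. Choose $\gamma\in(0,1)$ with $(A_0+2)^\gamma\le2$, and then $\eps$ with $\eps^\gamma\le1/10$. Follow Brownian motion through successive discs $B(z,d(z)/4)$. Each disc reduces the depth by a fixed factor with a fixed probability. So the number of discs needed to reduce it by the factor $\eps$, or to travel $A_0$ times the initial depth, is tight uniformly in $R$.

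By Lemma \ref{lem:exit}, if $r_1$ is large and $d(f)\ge r_1$, the walk reaches depth $\eps d(f)$ before leaving $B(f,A_0d(f))$ with probability at least $4/5$. Stop at the first of these two events, and repeat as long as the depth is at least $r_1$. The successive depths satisfy $\E[d_{j+1}^\gamma\mid d_j]\le d_j^\gamma/2$. Hence $\E(\sum_jd_j)^\gamma\le2d(f)^\gamma$. With probability at least $1/2$, the walk therefore visits a vertex of depth in $[r_1/2,2r_1]$ before it travels the distance $Cd(f)$.

Now let $f$ be such a vertex. Let $Q$ be the largest lattice hexagon centered at $f$ whose interior lies in $R$. Its radius is comparable to $r_1$, and its boundary contains a vertex of $\partial R$. Let $H$ be the probability of absorption before leaving $B(f,Ar_1/2)$, where $A$ is large enough for this disc to contain $Q$. Then $H$ is a potential on $Q$ with maximum $1$, so $H(f)\ge c$ by Proposition \ref{prop:hex}. By the maximum principle, there is a path from $f$ to $\partial R$ along which $H\ge H(f)$. This path is a gate.
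\end{proof}

For $\rho<|f|$, let $V$ be the component of $R\cap B(f,\rho)$ containing $f$. Let $\Omega(f,\rho)$ consist of $V$ and of the points which $V$ separates from $0$. By \eqref{eq:diam},
\begin{equation}\label{eq:Omega}
\diam\varphi\big(\Omega(f,\rho)\big)\le C\big(\rho/d(0)\big)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:beurling}
Let $r_2=10Ar_1$, and suppose that $f$ is joined to $0$ by a path of depth at least $r_2$. Then the walk from $f$ leaves $\Omega(f,\rho)$ before absorption with probability at most $C(d(f)/\rho)^\alpha$.
\end{proposition}

\begin{proof}
Consider the radii $\rho_j=(100A)^jd(f)<\rho/2$, with $j\ge1$. Each circle $\partial B(f,\rho_j)$ meets the connected set $\partial R$. Let $U_j$ be the component of $\{d>r_1\}\cap B(f,\rho_j)$ containing $f$. The given path can enter or leave $U_j$ only through arcs of the circle, whose endpoints have depth $r_1$. It crosses one of these arcs an odd number of times. Replace that arc by a nearby lattice path, and extend it at both ends by gates. The gates do not meet the given path.

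We obtain a path $\sigma_j$ of good vertices, from $\partial R$ to $\partial R$, which separates $f$ from $0$ and lies in $\{\rho_j/2\le|z-f|\le2\rho_j\}$. Since $\sigma_j$ is joined to $f$ inside $B(f,2\rho_j)$, these separating paths are nested. A walk which leaves $\Omega(f,\rho)$ must therefore visit $\sigma_1,\sigma_2,\dots$ in this order. From $\sigma_j$, it is absorbed before reaching $\sigma_{j+1}$ with probability at least $c$.
\end{proof}

\section{Explicit formula for the inverse Kasteleyn matrix}\label{sec:formula}

Let $w$ have large depth, and let $W_w$ be the potential of $K^{-1}(\cdot,w)$, extended by zero outside $R$. It is multivalued, with period $\pm\chi(w)$ around $w$. Its increments along $\partial R$ vanish, except for an increment $-\chi(w)$ at $b_0$.

We choose a branch as follows. Cut $R$ along a simple lattice path which follows the segment from $w$ towards a nearest boundary point down to depth $r_1$, and then follows a gate. We can normalize $W_w$ so that its boundary values are $0$ on one of the two arcs between $b_0$ and the cut, and $\pm\chi(w)$ on the other. Note that $|\chi(w)|\le|G(w)|$.

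\begin{proposition}\label{prop:W}
There is $r_3$ such that $|W_w|\le C|G(w)|$ outside $B(w,r/8)$ whenever $r=d(w)\ge r_3$.
\end{proposition}

\begin{proof}
Let $N$ be the maximum of $|W_w|$ outside $B(w,r/8)$. If the claim fails, there is a sequence along which $r\to\infty$ and $N/|G(w)|\to\infty$.

Let $f$ lie next to the circle $\partial B(w,r/4)$, or on the part of the cut outside this circle. With probability at least $c$, the walk from $f$ follows the circle for at most half a turn, follows the cut to depth at most $r/(100A)$, and is then absorbed nearby. This uses Lemma \ref{lem:exit} and Proposition \ref{prop:kill}; the first steps are omitted if $f$ is already further along. Stop the walk if it strays from this route. The stopped walk avoids $B(w,r/8)$. Both it and the cut avoid a ray from $w$, so its net number of crossings of the cut is bounded. Optional stopping gives
\begin{equation}\label{eq:contract}
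|W_w(f)|\le(1-c)N+C|G(w)| .
\end{equation}
By the maximum principle, \eqref{eq:contract} holds everywhere outside $B(w,r/4)$.

The difference $K^{-1}(\cdot,w)-K_\infty^{-1}(\cdot,w)$ is a black state on $B(w,r/2)$. By Lemmas \ref{lem:grad} and \ref{lem:approx}(a), it is $O(N/(r|G(w)|))$ there. On the annulus $r/8\le|z-w|\le r/3$, the contribution of $K_\infty^{-1}$ to the oscillation of $W_w/N$ tends to zero. So along a subsequence, $W_w/N$ converges on the rescaled annulus to a function which extends harmonically to the whole disc. By \eqref{eq:contract}, this function is at most $1-c$ in modulus on the circle of radius $1/4$, and hence inside it. Thus $N\le(1-c+o(1))N$, a contradiction.
\end{proof}

Now let $R=R_\delta$ be as in Theorem \ref{thm:main}. By Proposition \ref{prop:mod} and Lemma \ref{lem:approx}(a), we can pass to a subsequence along which $G(\cdot/\delta)/|G(0)|$ converges to a holomorphic function $g$ without zeros in $D$. We may also assume that $\varphi(b_0)\to\beta\in\partial\DD$. Let $\Phi$ be a conformal map of $D$ onto the upper half-plane which sends the prime end $\beta$ to $\infty$.

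\begin{theorem}\label{thm:K}
Let $z=\delta b$ and $z'=\delta w$ lie in a compact subset of $D$. Then
\begin{equation}\label{eq:Kbound}
|K^{-1}(b,w)|\le C/(1+|b-w|).
\end{equation}
Along the subsequence, uniformly for $|z-z'|$ bounded below,
\begin{equation}\label{eq:Kformula}
\frac{K^{-1}(b,w)}\delta=\Re\left[\frac{i\eta_b\Phi'(z)}{\pi g(z)}\left(\frac{\eta_wg(z')}{\Phi(z)-\Phi(z')}+\frac{\overline{\eta_wg(z')}}{\Phi(z)-\overline{\Phi(z')}}\right)\right]+o(1).
\end{equation}
\end{theorem}

\begin{proof}
Propositions \ref{prop:W} and \ref{prop:mod} and Lemma \ref{lem:grad} give $K^{-1}(b,w)=O(\delta)$ for $|b-w|\ge d(w)/3$. Closer to $w$, Lemma \ref{lem:approx}(a) gives $K^{-1}-K_\infty^{-1}=O(\delta)$. This proves \eqref{eq:Kbound}.

For \eqref{eq:Kformula}, it suffices to treat sequences along which $z'$, $\eta_w$ and the rescaled cut converge. After a further extraction, $\delta^{-1}K^{-1}(b,w)=\Re(\eta_bF(z))+o(1)$. Here $F$ is holomorphic in $D\setminus\{z'\}$, and by \eqref{eq:full} it has a simple pole at $z'$ with residue $i\eta_w/\pi$. By \eqref{eq:potlim}, $W_w/|G(0)|$ converges to a branch of $U=\frac12\Re\int gF\,dz$. By Proposition \ref{prop:W}, this branch is bounded away from $z'$.

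By \eqref{eq:diam}, the image of the limiting cut under $\varphi_D$ ends at a single point $\beta'\in\partial\DD$. Let $\zeta\in\partial\DD\setminus\{\beta,\beta'\}$. By \eqref{eq:Omega}, we can fix $\rho>0$ such that $\Omega(f,\rho/\delta)$ avoids $b_0$, the cut and $B(w,d(w)/8)$ whenever $\varphi(f)$ is close to $\zeta$. Proposition \ref{prop:beurling} then shows that $U$ takes at $\zeta$ the limiting boundary value of $W_w/|G(0)|$. So $U$ is constant on each arc between $\beta$ and $\beta'$, and if $\beta'\ne\beta$ its jump at $\beta'$ is its period.

Let $F_*$ be the coefficient of $\eta_b$ inside the square brackets in \eqref{eq:Kformula}, and let $U_*=\frac12\Re\int gF_*\,dz$. The form $gF_*\,dz$ is imaginary along the real axis of the variable $\Phi$, and $U_*$ is bounded near $\Phi=\infty$. Also, $F_*$ has the same residue as $F$. So $U-U_*$ is a bounded, single-valued harmonic function with the same boundary value at all but two points. It is constant, and hence $F=F_*$.
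\end{proof}

\section{Height fluctuations}\label{sec:height}

\subsection{Height differences}\label{sec:diff}

\begin{proposition}\label{prop:diff}
Let $\xi_\delta\to\xi$ uniformly, where $\xi$ is continuous and all supports lie in a fixed compact subset of $D$. Suppose that $\sum_f\xi_\delta(\delta f)=0$. Then all moments of $\bar h(\xi_\delta)$ converge to those of a centered Gaussian of variance $\mathcal E(\xi)$.
\end{proposition}

\begin{proof}
The $n$-th moment is a weighted average, with bounded densities, of the quantities
\begin{equation}\label{eq:prod}
\E\prod_{j=1}^n\big(\bar h(f_j)-\bar h(f_j')\big),\qquad \bar h(f)=h(f)-\E h(f).
\end{equation}
First let the $2n$ rescaled points have distinct limits. Join the pairs by disjoint paths, sum \eqref{eq:det} along the paths, and insert \eqref{eq:Kformula}. Write $x^+=x$ and $x^-=\bar x$. Apart from the denominators involving $\Phi$, each edge contributes a factor
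\[
\frac{is}{2\pi}\,\delta K(w,b)\,(\eta_b\Phi'/g)^s(\eta_wg)^t,\qquad s,t\in\{+,-\}.
\]
If $s\ne t$, this is a smooth multiple of $\delta\,dO$ or of its conjugate, and its sum along the path tends to zero. If $s=t$, then $g$ cancels and the factor becomes $\frac{is}{2\pi}d\Phi^s$. Next we use the identity \cite{K01}
\[
\det\Big[\frac{\one_{j\ne k}}{x_j-x_k}\Big]=\sum_{\text{pairings}}\ \prod_{\{j,k\}}\frac1{(x_j-x_k)^2}.
\]
It shows that \eqref{eq:prod} tends to a sum over pairings. Each pair contributes the double integral along two paths of
\[
-\frac1{4\pi^2}\sum_{s,s'}ss'\,\frac{d\Phi(z)^s\,d\Phi(z')^{s'}}{(\Phi(z)^s-\Phi(z')^{s'})^2}=\frac1\pi\,d_zd_{z'}\mathcal G_D(z,z').
\]
This is Wick's formula, and the limit does not depend on the subsequence.

It remains to dominate \eqref{eq:prod}. Let $\ell$ be one plus the least distance between the $2n$ points. Choose a direction which makes an angle at least $c(n)$ with all their nonzero differences. Start the paths as rays close to this direction, fanning out in the order of the transverse coordinates. Once they are a distance $c/\delta$ apart, join them in pairs by paths which stay that far apart. An edge at distance $t$ along its path from the nearer endpoint is then at distance at least $c(\ell+t)-C$ from the other paths. By \eqref{eq:det} and \eqref{eq:Kbound}, the modulus of \eqref{eq:prod} is at most
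\[
C\Big(\sum_{0\le t\le C/\delta}\frac1{\ell+t}\Big)^n\le C\big(1+|\log(\delta\ell)|\big)^n .
\]
Repeated edges occur only when $\ell+t=O(1)$, and they obey the same bound because $\one_e^2=\one_e$. The bound is uniformly integrable, which completes the proof.
\end{proof}

\subsection{Decorrelation near the edge}\label{sec:decor}

Proposition \ref{prop:diff} determines the limit up to a random additive constant. To remove that constant, we show that the heights near two different parts of the edge are almost uncorrelated.

Let $w_0$ be a white triangle with a side on $\partial R$. The boundary sides of $b_0$ and $w_0$ divide the boundary vertices into two arcs. Let $u$ be the harmonic function for the walk which equals $0$ on one arc and $1$ on the other.

\begin{lemma}\label{lem:loops}
For interior vertices $f$ and $f'$,
\[
0\le\Cov(h(f),h(f'))\le C\min\big(d(f),d(f')\big)\,\big(u(f)+1-u(f')\big).
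\]
\end{lemma}

\begin{proof}
Let $h'$ be the height of a uniform matching of $\Gamma\setminus\{b_0,w_0\}$, where we set $\one_e=1$ on the two boundary sides. We can normalize it so that $h'-h$ equals $0$ on one arc and $1$ on the other. Replacing $u$ by $1-u$ only exchanges the roles of $f$ and $f'$, so we may assume that these are the boundary values of $u$. By Jacobi's formula for the inverse of a submatrix, removing $b_0$ and $w_0$ changes the probability of an edge by
\[
-K(w,b)\chi(w)K^{-1}(b,w_0)/\chi(w_0).
\]
So $\E h'-\E h$ is a potential, and therefore equals $u$.

Uniform height functions are monotone in their boundary values, as one sees by coupling heat-bath dynamics. Choose $h_1\le h'$ with $h_1$ distributed as $h$, and let $h_2$ be an independent copy of $h$. The superposition of the matchings of $h_1$ and $h_2$ consists of double edges and loops. Given the loops, $h_1-h_2$ jumps across them by independent fair signs. Hence $2\Cov(h(f),h(f'))=\E N$, where $N$ is the number of loops surrounding both $f$ and $f'$. Clearly $N\le C\min(d(f),d(f'))$.

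The superposition for $h'$ and $h_2$ contains in addition a path from $b_0$ to $w_0$. By the symmetry of the loop signs, $u(f)$ is the probability that $f$ is on the side of this path containing the arc $\{u=1\}$. The vertices bordering the path on the other side form a chain, connected to $\partial R$, on which $h'-h_2=0$.

With probability $\frac12\PP(N\ge1)$, there is an outermost loop around $f$ and $f'$ and its sign is positive. On the vertices bordering this loop from inside, $h'-h_2\ge h_1-h_2=1$. The chain cannot enter the loop, so $f$ and $f'$ are on the same side of the path. That event has probability at most $u(f)+1-u(f')$.
\end{proof}

\begin{proposition}\label{prop:decor}
Let $I,I'$ be disjoint closed arcs of $\partial\DD$. Let $E,E'\subset D$ be compact sets whose images under $\varphi_D$ are sufficiently close to $I$ and $I'$ respectively, and let $s=\max_{E\cup E'}\operatorname{dist}(\cdot,\partial D)$. Then
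\[
\limsup_{\delta\to0}\ \max_{\delta f\in E,\ \delta f'\in E'}\Cov(h(f),h(f'))\le Cs^\alpha,
\]
with $C$ independent of $E$ and $E'$.
\end{proposition}

\begin{proof}
By planarity, any $C$ consecutive boundary sides include sides of both colors. So we can choose $b_0$ and $w_0$ whose images under $\varphi$ tend to the midpoints of the two arcs of $\partial\DD\setminus(I\cup I')$. Label the arcs so that $u=0$ near $I$.

Let $\gamma$ be a lattice path which follows the segment from $f$ towards a nearest boundary point, and stops at a vertex $f_0$ of depth about $4\max(r_0,r_2,r_3)$. Define $\gamma'$ and $f_0'$ in the same way. Since $D$ is bounded, $s$ is small. By \eqref{eq:Omega}, we can fix $\rho>0$, independent of $E$ and $E'$, with the following property. For $y$ near $\gamma$ the set $\varphi(\Omega(y,\rho/\delta))$ lies in a small neighborhood of $I$, and for $y$ near $\gamma'$ it lies in a small neighborhood of $I'$. The cuts and the discs $B(w,d(w))$ attached to triangles $w$ along the two paths lie in these sets.

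Let $(w,b)$ border an edge of $\gamma$ at depth $r$, and let $(w',b')$ border an edge of $\gamma'$ at depth $r'$. For $y\in B(b,r/2)$, the function $W_{w'}$ is harmonic on $\Omega(y,\rho/\delta)$ and constant on the adjacent part of $\partial R$. By Proposition \ref{prop:W} it is $O(|G(w')|)$ there. Proposition \ref{prop:beurling} and Lemma \ref{lem:grad} give
\[
|K^{-1}(b,w')|\le C\,\frac{|G(w')|}{|G(b)|}\,\frac{(\delta r)^\alpha}r .
\]
The symmetric bound holds for $K^{-1}(b',w)$. In the product of the two, the factors $|G|$ cancel by Proposition \ref{prop:mod}. Summing \eqref{eq:det} over $r,r'\le Cs/\delta$, we obtain
\[
\big|\Cov\big(h(f)-h(f_0),\,h(f')-h(f_0')\big)\big|\le Cs^{2\alpha}.
\]
This differs from $\Cov(h(f),h(f'))$ by three covariances, each of which involves a vertex of bounded depth. By Proposition \ref{prop:beurling}, we have $u\le Cs^\alpha$ on $\gamma$ and $1-u\le Cs^\alpha$ on $\gamma'$. By Lemma \ref{lem:loops}, each of the three is $O(s^\alpha)$.
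\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix disjoint closed arcs $I,I'\subset\partial\DD$. Consider a smooth probability measure on $\DD$ whose angle has a fixed smooth law on $I$, and whose radius is independent of the angle and lies in $(1-2\eps,1-\eps)$. Let $\nu$ be the density of its pullback to $D$. Define $\nu'$ from $I'$ in the same way. Comparison with rotation invariant measures gives $\mathcal E(\nu),\mathcal E(\nu')=O(\eps)$. We adjust $\nu$ and $\nu'$ by factors $1+o(1)$ so that their Riemann sums equal one. Then
\[
\Var\bar h(\nu)\le\Var\bar h(\nu-\nu')+2\Cov\big(\bar h(\nu),\bar h(\nu')\big).
\]
Propositions \ref{prop:diff} and \ref{prop:decor} give
\begin{equation}\label{eq:zero}
\lim_{\eps\to0}\ \limsup_{\delta\to0}\ \Var\bar h(\nu)=0 .
\end{equation}

Now let $\xi\in C_c(D)$, and put $m_\delta=\delta^2\sum_f\xi(\delta f)$, so that $m_\delta\to m=\int\xi$. Write
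\[
\bar h(\xi)=\bar h(\xi-m_\delta\nu)+m_\delta\bar h(\nu).
\]
By Proposition \ref{prop:diff}, the first term converges, with its moments, to a centered Gaussian of variance $\mathcal E(\xi-m\nu)$. This variance tends to $\mathcal E(\xi)$ as $\eps\to0$. By \eqref{eq:zero}, the second term is negligible in $L^2$. This proves the theorem. \qed

\appendix

\section{The Harnack inequality up to the edge}\label{app}

We prove Proposition \ref{prop:hex}. Normalize $|G(f)|=1$, and let $\psi$ be the black state of $W$. The obstacle to propagating bounds outwards is a state which alternates in sign along a single row, as at a classical zigzag edge. We show that planarity rules this out.

\subsection{The central hexagon}

Let $Q_0$ be the lattice hexagon with center $f$ and radius $\lfloor\kappa r\rfloor$, where $\kappa$ is a small constant. By the maximum principle, some path joins $Q_0$ to $\partial Q$ with $W\ge\max_{Q_0}W$ along it. By Lemma \ref{lem:exit}, the walk from $f$ makes a loop around $Q_0$ inside $Q$ with probability at least $c$, and it then meets this path. Hence $\max_{Q_0}W\le CW(f)$. By Proposition \ref{prop:mod} and \eqref{eq:pot}, we have on $Q_0$
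\begin{equation}\label{eq:induct}
|\chi|\le C,\qquad |\psi|\le CW(f),\qquad W\le CW(f).
\end{equation}

\subsection{Adding a strip}

We pass from $Q_0$ to $Q$ by moving the six sides outwards in turn, one lattice line at a time. We show that \eqref{eq:induct} persists, with constants which may now depend on $r$. Each step adds a strip of triangles of length at least $\kappa r-C$. Call a triangle of the strip \emph{upright} if its base lies on the old side, and \emph{inverted} otherwise.

Consider a state which lives on the upright triangles. Its new values are bounded by the old ones, by the equations at the triangles across the bases. Consider next a state which lives on the inverted triangles. Its new values $y_n$ satisfy $ay_n+a'y_{n+1}=O(\text{old values})$, where $a,a'>0$ are side lengths. So for some real $t$,
\begin{equation}\label{eq:row}
y_n=t\,(-a/a')^n+O(\text{old values}).
\end{equation}
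It remains to bound $t$.

\subsection{The bound on $\chi$}

Suppose that $\chi$ alternates in sign, possibly weakly, on $n$ consecutive white triangles of a strip in $Q$. The path along the strip turns by the same angle at each black triangle. As in the proof of Proposition \ref{prop:count}, $\theta$ then changes by at least $cn-C$. By \eqref{eq:log},
\begin{equation}\label{eq:n0}
n\le n_0,\qquad\text{with $n_0$ independent of $r$.}
\end{equation}
If the inverted triangles are white and $|t|$ is large in \eqref{eq:row}, then $\chi$ alternates along the whole strip. For large $r$ this contradicts \eqref{eq:n0}. By induction, $|\chi|\le C(r)$ on all of $Q$.

\subsection{The bound on $\psi$}

Now let the inverted triangles be black, and denote the upright ones by $w_n$. We claim that $(-1)^n\chi(w_n)$ takes a value at least $c(r)>0$ and a value at most $-c(r)$.

If not, fix $r$ and the strip, and take a limit of states $\chi$ on $Q$ such that $(-1)^n\chi(w_n)$ does not take both signs. By Proposition \ref{prop:mod}, the limiting map $G$ has no zero at distance more than $r_0$ from $\partial Q$. So \eqref{eq:log} and \eqref{eq:n0} still hold there. Consider the parallel strip $k$ lines further in, where $k$ is a large multiple of $r_0$. Along it, the sequence $(-1)^n\chi$ has at least $cr/n_0$ strict changes of sign. By the equation for $\chi$, moving out by one strip replaces this sequence $y_n$ by a constant multiple of $ay_n-a'y_{n+1}$. By the discrete Rolle theorem, this loses at most one change of sign. For large $r$, a change of sign survives all $k$ steps. This contradiction proves the claim.

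The value of $W$ at the apex of $w_n$ differs from its value at an old vertex by the increment \eqref{eq:pot} along a side shared with an inverted triangle. By \eqref{eq:row} applied to $\psi$, it equals
\[
\pm\,t\,a\,(-a/a')^n\chi(w_n)+O(W(f)),
\]
with a sign independent of $n$. Since $W\ge0$, the claim gives $|t|\le C(r)W(f)$.

Whichever color is inverted, the bounds on $\chi$ and $\psi$ thus extend to the new strip. The bound on $W$ then follows from \eqref{eq:pot}. After at most $6r$ steps, \eqref{eq:induct} holds on $Q$. \qed

\end{document}
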